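\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
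\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Classification of isospectral hyperbolic Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em 2020 Mathematics Subject Classification}: 57K32, 58J53, 11G35.}
\thanks{{\em Key words and phrases}: hyperbolic 3-manifolds, Dehn filling, length spectrum, commensurability, Zilber-Pink conjecture.}

\begin{abstract}
Fix $V>0$. We show that, with finitely many exceptions, a closed hyperbolic $3$-manifold of volume at most $V$ is commensurable to every hyperbolic $3$-manifold isospectral to it. This answers a question of Reid for all but finitely many Dehn fillings of any given manifold. Further, again with finitely many exceptions, every isospectral pair of volume at most $V$ comes from Sunada's construction.
\end{abstract}
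\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Most known isospectral manifolds come from a theorem of Sunada \cite{sunada}. For hyperbolic $3$-manifolds\footnote{These are always connected, orientable, complete and of finite volume, and they are counted up to isometry. Isometries and coverings may reverse orientation.} it reads as follows.

\begin{theorem}[Sunada]\label{sunada}
Let $\cN=\HH/\Gamma$ and $\cN'=\HH/\Gamma'$ be hyperbolic $3$-manifolds. Suppose $\Gamma$ and $\Gamma'$ lie in a lattice $\Omega\subset\Isom(\HH)$, and the representations $\CC[\Omega/\Gamma]$ and $\CC[\Omega/\Gamma']$ of $\Omega$ are isomorphic. Then $\cN$ and $\cN'$ have the same length spectrum. If they are closed, their Laplacians on $p$-forms have the same spectrum for every $p$.
\end{theorem}

Here the \textit{length spectrum} lists the lengths of the primitive closed geodesics with multiplicity. We call two manifolds a \textit{Sunada pair} if they are isometric to some $\cN$ and $\cN'$ as in the theorem. A Sunada pair is \textit{commensurable}, that is, it has a common finite cover. So are the arithmetic isospectral pairs of Vign\'eras \cite{vigneras}. This leads to a well-known question \cite{reid1,reid2}.

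\begin{question}[Reid]\label{Q1}
Are two hyperbolic $3$-manifolds with the same Laplace spectrum, or with the same length spectrum, commensurable?
\end{question}

One can also ask for a classification.

\begin{question}\label{Q2}
Which isospectral pairs of hyperbolic $3$-manifolds are Sunada pairs?
\end{question}

For arithmetic manifolds, Question \ref{Q1} has a positive answer by Reid \cite{reid1} and Chinburg-Hamilton-Long-Reid \cite{chlr}. Linowitz-McReynolds-Pollack-Thompson \cite{lmpt} gave an effective form, and Prasad-Rapinchuk \cite{pr} treated arithmetic quotients of other symmetric spaces. However, only finitely many arithmetic hyperbolic $3$-manifolds have volume below a given bound \cite{borel}. In the non-arithmetic case, Futer-Millichap \cite{fm} built incommensurable pairs of volume comparable to $n$ whose length spectra agree up to length $n$. Concerning Question \ref{Q2}, Pesce \cite{pesce} proved a converse of Sunada's theorem for generic invariant Riemannian metrics, and Wolpert \cite{wolpert} showed that a generic hyperbolic surface is determined by its spectrum. Both results depend on deforming the metric, which Mostow rigidity forbids here. To our knowledge, neither question has been answered for the Dehn fillings of a general cusped manifold.

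We answer both questions for every manifold that has a closed geodesic which is short in terms of its volume. Let $\cL(\cN)$ be the set of lengths of all closed geodesics of $\cN$, primitive or not, and let $\sys\cN:=\min\cL(\cN)$. Our first theorem uses neither multiplicities nor rotation angles, and it needs only an inclusion of finitely many lengths.

\begin{theorem}\label{mainA}
For every $V>0$ there exist $\epsilon,L,D>0$ with the following property. Let $\cN$ and $\cN'$ be hyperbolic $3$-manifolds of volume at most $V$ such that
\begin{equation*}
\sys\cN<\epsilon\quad\text{and}\quad \cL(\cN)\cap(0,L]\subset\cL(\cN').
\end{equation*}
Then some cover of $\cN$ of degree at most $D$ also covers $\cN'$.
\end{theorem}

When multiplicities are taken into account, we obtain a converse of Theorem \ref{sunada}.

\begin{theorem}\label{mainB}
For every $V>0$ there exist $\epsilon,L>0$ with the following property. Let $\cN$ and $\cN'$ be hyperbolic $3$-manifolds of volume at most $V$ with $\sys\cN<\epsilon$. Then the following are equivalent:
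\begin{enumerate}
\item the length spectra of $\cN$ and $\cN'$ agree up to length $L$;
\item $\cN$ and $\cN'$ are a Sunada pair.
\end{enumerate}
If $\cN$ and $\cN'$ are closed, these are also equivalent to
\begin{enumerate}
\item[(3)] the Laplacians on functions of $\cN$ and $\cN'$ have the same spectrum.
\end{enumerate}
\end{theorem}

Only finitely many manifolds of volume at most $V$ have $\sys\cN\geq\epsilon$. Our method says nothing about these, so Question \ref{Q1} is not answered for every manifold. The constants come from a compactness argument and are not effective.

\subsection{Application}
The Laplace spectrum determines the volume, so for isospectral manifolds nothing has to be assumed about $\cN'$.

\begin{corollary}\label{cor1}
For every $V>0$, all but finitely many closed hyperbolic $3$-manifolds $\cN$ of volume at most $V$ have the following property. Every closed hyperbolic $3$-manifold isospectral to $\cN$ on functions forms a Sunada pair with $\cN$. Hence it is commensurable to $\cN$ and isospectral to $\cN$ on $p$-forms for every $p$. In particular, this holds for all but finitely many closed hyperbolic manifolds obtained by Dehn filling a given cusped one.
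\end{corollary}

The next two statements have no exceptional set. See \cite{buser} for related results on surfaces.

\begin{corollary}\label{cor2}
For every $V>0$ there exist $c,L>0$ such that, among hyperbolic $3$-manifolds of volume at most $V$,
\begin{enumerate}
\item at most $c$ share the same set $\cL(\cN)$;
\item any two whose length spectra agree up to length $L$ have the same length spectrum.
\end{enumerate}
\end{corollary}

\subsection{Key Idea}
The strategy comes from Jeon's classification of Dehn fillings by their core holonomies \cite{jeon}. He views a pair of Dehn fillings as one point on a product of two varieties. A coincidence of invariants puts this point on an algebraic subgroup of small dimension. Known cases of the Zilber-Pink conjecture then turn infinitely many coincidences into an identity along a subvariety of positive dimension. (For another use of unlikely intersections on character varieties, see \cite{mm}.)

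Suppose we have a sequence of counterexamples $(\cN_i,\cN'_i)$ to Theorem \ref{mainA}. We may assume they are Dehn fillings of fixed manifolds $\HH/\Gamma$ and $\HH/\Gamma'$. Their holonomies and the complex conjugates of these define points on a product of representation varieties. Let $\cZ$ be the Zariski closure of these points. The length of $\gamma\in\Gamma$ in $\cN_i$ occurs in $\cN'_i$, either as the length of one of finitely many elements of $\Gamma'$ or as a large multiple of the length of a core. The second possibility is an unlikely intersection with a $1$-dimensional algebraic subgroup. We rule it out for most $\gamma$ by a theorem of Bombieri-Masser-Zannier, which is also used in \cite{jeon}. A Galois argument in the spirit of \cite{chlr,pr} then shows that most $\gamma$ have a \textit{partner} in $\Gamma'$ with the same trace function on $\cZ$, up to sign and mirror image.

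It remains to recover the group from this unmarked set of functions. Studying a coincidence of lengths along a whole family goes back to Wolpert \cite{wolpert}. In our situation the useful feature is that a peripheral element $p$ of a filled cusp is parabolic at one point of $\cZ$, while its eigenvalue is a non-constant function. Thus the trace of $gp^n$ grows linearly in $n$ at that point, but exponentially for an absolute value on the function field of $\cZ$. Only elements that make a single long excursion into a cusp behave in this way. So the partner of $gp^n$ has the same shape, and the equality of traces becomes a unit equation. Applying this twice, to words $g_1p^mgp^n$, we recover the matrix of $g$ up to finitely many choices. This covers $\Gamma$ by finitely many cosets, and a lemma of B. H. Neumann gives commensurability. The same argument produces many elements whose only partners are the obvious ones, which yields Theorem \ref{mainB}.

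\subsection{Outline of the paper}
Section \ref{Back} states the results we quote, and Section \ref{Prem} proves four elementary lemmas. In Section \ref{ZP} we construct $\cZ$ and the partners. The central result, Theorem \ref{rigid}, is proved in Sections \ref{RI}-\ref{RII}. The theorems and corollaries above are deduced in Section \ref{Proofs}.

\section{Background}\label{Back}
\subsection{Dehn filling}
Fix a point $o\in\HH$. We use the theory of J{\o}rgensen and Thurston in the following form. See \cite[Chapter 5]{thurston} or \cite[Chapter E]{bp}.

\begin{theorem}[J{\o}rgensen-Thurston]\label{JT}
Let $(\cN_i)_{i\geq1}$ be hyperbolic $3$-manifolds of bounded volume. After passing to a subsequence, there exist a hyperbolic $3$-manifold $\cM=\HH/\Gamma$ and representations $\rho_i:\Gamma\to\SL_2\CC$, converging to a lift $\rho_0$ of the inclusion $\Gamma\subset\PSL_2\CC$, with the following properties.
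\begin{enumerate}
\item $\cN_i$ is isometric to $\HH/\Gamma_i$, where $\Gamma_i$ is the image of $\rho_i$ in $\PSL_2\CC$. It is obtained by Dehn filling a fixed, possibly empty, set of cusps of $\cM$. The peripheral subgroup of a filled cusp maps onto the cyclic group of a closed geodesic, called a core. The lengths of the cores tend to $0$.
\item For each $r>0$ there is a finite set $\Sigma\subset\Gamma$ such that, for large $i$, every element of $\Gamma_i$ moving $o$ by at most $r$ is the image of an element of $\Sigma$.
\item There is a ball in $\HH$, independent of $i$, which meets a lift of every closed geodesic of $\cN_i$ that is not a multiple of a core.
\end{enumerate}
\end{theorem}

Part (2) expresses the geometric convergence of $\Gamma_i$ to $\Gamma$, and part (3) holds because the thick parts have bounded diameter. If $\sys\cN_i\to0$, then at least one cusp is filled. It also follows that manifolds of volume at most $V$ have fundamental groups of bounded rank, and that only finitely many of them satisfy $\sys\cN\geq\epsilon$.

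Each $\rho_i$ is conjugate into $\SL_2\Qbar$ \cite[Chapter 3]{mr}. We conjugate by a convergent sequence so that the attracting fixed points of three chosen loxodromic elements are $0,1,\infty$. Then $\rho_i(\Gamma)\subset\SL_2\Qbar$ for all $i\geq0$, and we always assume this.

\subsection{Spectra}\label{spectra}
Let $\cN=\HH/\Gamma$. For a loxodromic $\delta\in\Gamma$, let $\ell(\delta)$ be its translation length, and let $\ell^{\mathrm{pr}}(\delta)$ be that of a generator of its centralizer in $\Gamma$. For $s\in\{0,1\}$ and $\ell>0$, set
\begin{equation*}
W^s_{\cN}(\ell):=\sum_{[\delta]\,:\,\ell(\delta)=\ell}\frac{\ell^{\mathrm{pr}}(\delta)}{|\tr^2\delta-4|^{s}},
\end{equation*}
where the sum is over conjugacy classes of $\Gamma$. Both functions are non-zero exactly on $\cL(\cN)$. The length spectrum up to length $L$ determines $W^0_\cN$ on $(0,L]$. If $\cN$ is closed, the Laplace spectrum on functions determines the volume and $W^1_\cN$, by the Selberg trace formula \cite[Chapter 5]{egm}.

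\subsection{Zilber-Pink conjecture and finiteness theorems}
We need the following case of the Zilber-Pink conjecture \cite[Theorem 1.6]{bmz}.

\begin{theorem}[Bombieri-Masser-Zannier]\label{BMZ}
Let $\mathcal{W}\subset(\CC^*)^n$ be a Zariski closed set defined over $\Qbar$, of dimension at most $n-2$. There is a finite set $B\subset\ZZ^n\setminus\{0\}$ such that every point $(X_1,\dots,X_n)\in\mathcal{W}$ of the form $(t^{a_1},\dots,t^{a_n})$, with $t\in\CC^*$ and $a_j\in\ZZ$, satisfies $X_1^{b_1}\cdots X_n^{b_n}=1$ for some $b\in B$.
\end{theorem}

We also use three classical results. See \cite{ess}, \cite[Theorem IX.4.3]{silverman} and \cite{neumann} respectively.

\begin{theorem}[Unit equation theorem]\label{unit}
Let $F$ be a field of characteristic $0$, let $\Theta\subset F^*$ be a finitely generated group, and let $n\geq2$. Up to scaling, $X_1+\cdots+X_n=0$ has only finitely many solutions in $\Theta^n$ with no vanishing non-empty proper subsum.
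\end{theorem}

\begin{theorem}[Siegel]\label{siegel}
Let $k$ be a number field and let $f\in k[X]$ have degree at least $3$ and no multiple root. Then $f(n)$ is a square in $k$ for only finitely many $n\in\ZZ$.
\end{theorem}

\begin{theorem}[B. H. Neumann]\label{neumann}
If a group is a finite union of cosets of subgroups, then one of these subgroups has finite index.
\end{theorem}

\section{Preliminary}\label{Prem}
The first two lemmas are used in Sections \ref{RI}-\ref{RII}. The other two are needed only for Theorem \ref{mainB}.

\subsection{Unit equations and cusp excursions}
\begin{lemma}\label{four}
Let $F$ be a field of characteristic $0$. Let $a,d,x\in F^*$ with $x$ not a root of unity, and let $a',d'\in F$. Suppose that
\begin{equation*}
ax^n+dx^{-n}=a'z_n+d'z_n^{-1}
\end{equation*}
for infinitely many $n$, where the $z_n$ lie in a finitely generated subgroup of $F^*$. Then, for all but finitely many of these $n$, the pair $(ax^n,dx^{-n})$ equals $(a'z_n,d'z_n^{-1})$ or $(d'z_n^{-1},a'z_n)$.
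\end{lemma}
\begin{proof}
Move all terms to the left and split the non-zero ones into minimal vanishing subsums. If $ax^n$ and $dx^{-n}$ lie in the same subsum, their ratio belongs to a finite set by Theorem \ref{unit}. This happens for only finitely many $n$. Otherwise each of them cancels exactly one of the other two terms.
\end{proof}

In the next lemma $\|\cdot\|$ is a matrix norm, so that $d(o,\delta o)=2\log\|\delta\|+O(1)$. We write $|\delta|$ for the word length with respect to a finite generating set.

\begin{lemma}\label{excursion}
Let $\HH/\Gamma$ be a hyperbolic $3$-manifold, and choose one peripheral subgroup for each cusp.
\begin{enumerate}
\item Every loxodromic $\delta\in\Gamma$ has a conjugate in $\Gamma$ of norm $O(1+|\tr\delta|)$.
\item Suppose that $\delta_n\in\Gamma$ satisfies $\|\delta_n\|\leq Cn$ and $|\delta_n|\geq n/C$ for infinitely many $n$, with $C$ fixed. Then there exist $f,f'\in\Gamma$ and a chosen peripheral subgroup $\Pi$ such that $\delta_n\in f\,\Pi f'$ for infinitely many of these $n$.
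\end{enumerate}
\end{lemma}
\begin{proof}
Choose a $\Gamma$-invariant family of open horoballs centered at the parabolic fixed points, at mutual distance at least $1$ and not containing $o$. The group $\Gamma$ acts cocompactly on their complement $X$. The axis of $\delta$ meets $X$, so a conjugate of $\delta$ moves $o$ by at most $\ell(\delta)+O(1)$. As $e^{\ell(\delta)/2}\leq1+|\tr\delta|$, this gives (1).

The segment from $o$ to $\delta_no$ has length $D\leq2\log n+O(1)$. It crosses at most $D+1$ horoballs, in subsegments of lengths $D_1\geq D_2\geq\cdots$. Put $D_1=0$ if it crosses none. Note that $D_j\leq D/2$ for $j\geq2$. The $j$-th subsegment can be replaced by a path on the horosphere of length $2\sinh(D_j/2)\leq e^{D_j/2}$. The word metric is quasi-isometric to the path metric of $X$, and so
\begin{equation*}
n/C\leq|\delta_n|=O\big(e^{D_1/2}+(D+1)e^{D/4}\big)=O\big(e^{D_1/2}+\sqrt n\log n\big).
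\end{equation*}
Hence $D_1\geq2\log n-O(1)\geq D-O(1)$ for large $n$. Thus the segment enters some horoball at bounded distance from $o$ and leaves it at bounded distance from $\delta_no$. For infinitely many $n$ this is the same horoball, with stabilizer $f\Pi f^{-1}$, say. The stabilizer acts cocompactly on the horosphere, so $d(f\pi_no,\delta_no)$ is bounded for suitable $\pi_n\in\Pi$. Therefore $(f\pi_n)^{-1}\delta_n$ takes finitely many values, which gives (2).
\end{proof}

\subsection{Counting conjugacy classes}
\begin{lemma}\label{classes}
In the setting of Theorem \ref{JT}, let $\delta,\delta'\in\Gamma$ be loxodromic. If they are not conjugate in $\Gamma$, their images are not conjugate in $\Gamma_i$ for large $i$. Moreover $\ell^{\mathrm{pr}}(\rho_i(\delta))\to\ell^{\mathrm{pr}}(\delta)$.
\end{lemma}
\begin{proof}
The axes and translation lengths of the images converge. So a conjugating element, after multiplication by a power of $\rho_i(\delta)$, moves $o$ by a bounded amount. By Theorem \ref{JT} (2), it is the image of some $\eta$ in a fixed finite set. If the same $\eta$ occurs infinitely often, then in the limit it conjugates $\delta$ to $\delta'$.

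In the same way, the centralizer of $\rho_i(\delta)$ in $\Gamma_i$ is generated by the image of some $\eta$ in a fixed finite set. Any $\eta$ that occurs infinitely often commutes with $\delta$, so it is a power of a generator $\delta_1$ of the centralizer of $\delta$. Since its image is primitive, $\eta=\delta_1^{\pm1}$.
\end{proof}

The next lemma is the usual computation behind Theorem \ref{sunada}.

\begin{lemma}\label{count}
Let $\Omega\subset\Isom(\HH)$ be a lattice and let $\gamma\in\Omega\cap\PSL_2\CC$ be loxodromic. There is $c_\gamma>0$ with the following property. For every torsion-free subgroup $\Lambda\subset\Omega\cap\PSL_2\CC$ of finite index,
\begin{equation*}
\sum_{[\delta]}\ell^{\mathrm{pr}}(\delta)=c_\gamma\,\chi_\Lambda(\gamma).
\end{equation*}
Here $[\delta]$ runs over the conjugacy classes of $\Lambda$ contained in the $\Omega$-conjugacy class of $\gamma$, and $\chi_\Lambda$ is the character of $\CC[\Omega/\Lambda]$.
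\end{lemma}
\begin{proof}
The centralizer $Z$ of $\gamma$ in $\Omega$ acts on the axis of $\gamma$ through a group of translations $a\ZZ$, $a>0$, with a kernel of finite order $b$. The map $\omega\Lambda\mapsto\delta=\omega^{-1}\gamma\omega$ matches the $Z$-orbits of fixed points of $\gamma$ in $\Omega/\Lambda$ with the classes in the sum. The orbit of $\omega\Lambda$ has size $[Z:Z\cap\omega\Lambda\omega^{-1}]=b\,\ell^{\mathrm{pr}}(\delta)/a$. Take $c_\gamma=a/b$.
\end{proof}

\section{Equal lengths and unlikely intersections}\label{ZP}
\subsection{The variety $\cZ$}
\begin{convention}\label{conv}
In Sections \ref{ZP}-\ref{RII}, $(\cN_i)$ and $(\cN'_i)$ are two sequences as in Theorem \ref{JT}, with data $(\Gamma,\rho_i)$ and $(\Gamma',\rho'_i)$, and $\sys\cN_i\to0$. For $\delta\in\Gamma'$ we also write $\rho_i(\delta)$ in place of $\rho'_i(\delta)$. For $\delta\in\Gamma\sqcup\Gamma'$ and $i\geq0$, the translation length of $\rho_i(\delta)$ is denoted by $\ell_i(\delta)$.
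\end{convention}

Consider the algebraic points
\begin{equation*}
y_i:=(\rho_i,\overline{\rho_i},\rho'_i,\overline{\rho'_i})\in\mathrm{Hom}(\Gamma,\SL_2)^2\times\mathrm{Hom}(\Gamma',\SL_2)^2,
\end{equation*}
where the bar is complex conjugation. Let $\cZ$ be minimal among the Zariski closed sets over $\Qbar$ that contain $y_i$ for infinitely many $i$. It is irreducible, and it contains the limit $y_0$. We discard the indices with $y_i\notin\cZ$.

Let $k_0\subset\CC$ be a number field over which $\cZ$ and $y_0$ are defined. Put $A:=k_0[\cZ]$, and let $K$ be its field of fractions. By minimality,
\begin{equation}\label{dense}
\text{an element of $A$ that vanishes at $y_i$ for infinitely many $i$ is zero.}
\end{equation}
Each $\delta\in\Gamma\sqcup\Gamma'$ defines two matrices $\rho(\delta),\tilde\rho(\delta)\in\SL_2A$, whose values at $y_i$ are $\rho_i(\delta)$ and $\overline{\rho_i(\delta)}$. Denote their traces by $T_\delta$ and $\tilde T_\delta$, and set
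\begin{equation*}
Q_\delta(X):=X^2-T_\delta\tilde T_\delta\,X+T_\delta^2+\tilde T_\delta^2-4\in A[X].
\end{equation*}
The discriminant of $Q_\delta$ is $(T_\delta^2-4)(\tilde T_\delta^2-4)$. If $\rho_i(\delta)$ has eigenvalues $\lambda^{\pm1}$, then the roots of $Q_\delta$ at $y_i$ are
\begin{equation}\label{roots}
|\lambda|^2+|\lambda|^{-2}=2\cosh\ell_i(\delta)\quad\text{and}\quad\lambda/\bar\lambda+\bar\lambda/\lambda\in[-2,2].
\end{equation}

\subsection{Multiples of the core lengths}
Call $\gamma\in\Gamma$ \textit{resonant} if, for every large $i$, the number $\ell_i(\gamma)$ is an integer multiple of the length of some core of $\cN'_i$.

\begin{proposition}\label{resonant}
The numbers $\ell_0(\gamma)$, for $\gamma$ resonant, span a finite-dimensional vector space over $\QQ$.
\end{proposition}
\begin{proof}
Suppose not, and put $n:=\dim\cZ+2$. The number of cores is fixed. So, by the pigeonhole principle, there are $\gamma_1,\dots,\gamma_n\in\Gamma$ such that the $\ell_0(\gamma_j)$ are linearly independent over $\QQ$ and, for infinitely many $i$, all the $\ell_i(\gamma_j)$ are integer multiples of the length of one core. For these $i$, the point
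\begin{equation*}
E_i:=\big(e^{\ell_i(\gamma_1)},\dots,e^{\ell_i(\gamma_n)}\big)
\end{equation*}
has the form $(t^{a_1},\dots,t^{a_n})$.

The equations $Q_{\gamma_j}(X_j+X_j^{-1})=0$, $1\leq j\leq n$, define a subset of $\cZ\times(\CC^*)^n$ with finite fibers over $\cZ$. The Zariski closure of its projection to $(\CC^*)^n$ has dimension at most $n-2$, and it contains every $E_i$ by \eqref{roots}. Theorem \ref{BMZ} gives a non-zero $b\in\ZZ^n$ with $\sum_jb_j\ell_i(\gamma_j)=0$ for infinitely many $i$. Letting $i\to\infty$ contradicts the independence.
\end{proof}

\subsection{Generic elements and partners}
Let $\tilde A$ be the integral closure of $A$ in $K$. It is finite over $A$, so evaluation at $y_0$ extends to a homomorphism from $\tilde A$ to a number field $k\subset\CC$ containing $k_0$. We enlarge $k$ so that it contains $e^{\ell_0(\gamma)}$ for finitely many resonant $\gamma$ whose lengths span the space in Proposition \ref{resonant}.

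\begin{definition}
An element $\gamma\in\Gamma\sqcup\Gamma'$ is \textit{generic} if $|\tr^2\rho_0(\gamma)-4|\notin k$. An element $\delta\in\Gamma\sqcup\Gamma'$ is a \textit{partner} of $\gamma$ if $\ell_i(\delta)=\ell_i(\gamma)$ for infinitely many $i$.
\end{definition}

Generic elements are loxodromic. They play the same role as the generic elements of \cite{pr}.

\begin{proposition}\label{partner}
Let $\gamma$ be generic.
\begin{enumerate}
\item Every partner $\delta$ of $\gamma$ satisfies $T_\gamma=\pm T_\delta$ or $T_\gamma=\pm\tilde T_\delta$. In particular $\ell_i(\delta)=\ell_i(\gamma)$ for all $i\geq0$.
\item Suppose $\gamma\in\Gamma$, and $\cL(\cN_i)\cap(0,L_i]\subset\cL(\cN'_i)$ for some $L_i\to\infty$. Then $\gamma$ has a partner in $\Gamma'$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) At $y_0$ the discriminant of $Q_\gamma$ equals $|\tr^2\rho_0(\gamma)-4|^2$, which is not a square in $k$. Hence the discriminant is not a square in $\tilde A$, nor in $K$. So $Q_\gamma$ is irreducible over $K$. By \eqref{roots} and \eqref{dense}, the resultant of $Q_\gamma$ and $Q_\delta$ is zero, and therefore $Q_\gamma=Q_\delta$. Thus the pairs $\{T_\gamma^2,\tilde T_\gamma^2\}$ and $\{T_\delta^2,\tilde T_\delta^2\}$ have the same sum and product, so they coincide.

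(2) We first show that $\gamma$ is not resonant. Put $E:=e^{\ell_0(\gamma)}>1$. If $\gamma$ were resonant, we would have $E^a\in k$ for some integer $a\geq1$. The polynomial $Q_\gamma$ evaluated at $y_0$ is irreducible over $k$. By \eqref{roots}, some $\sigma\in\mathrm{Gal}(\Qbar/k)$ therefore sends $E+E^{-1}$ into $[-2,2]$. Then $|\sigma(E)|=1$, which contradicts $\sigma(E)^a=E^a>1$.

So, for infinitely many $i$, the number $\ell_i(\gamma)$ is the length of a closed geodesic of $\cN'_i$ that is not a multiple of a core. These lengths are bounded. By Theorem \ref{JT} (3) and (2), the geodesics are represented by elements of a fixed finite subset of $\Gamma'$. One of these elements is a partner of $\gamma$.
\end{proof}

\section{Rigidity of partners I (one cusp excursion)}\label{RI}
\subsection{Statement}
We need a name for the commensurations that survive all the Dehn fillings in our sequences.

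\begin{definition}
Let $\Lambda_1,\Lambda_2\in\{\Gamma,\Gamma'\}$. An isometry $h$ of $\HH$ is \textit{admissible from $\Lambda_1$ to $\Lambda_2$} if there exist a subgroup $\Lambda\subset\Lambda_1$ of finite index with $h\Lambda h^{-1}\subset\Lambda_2$, and isometries $h_i$, such that
\begin{equation*}
\rho_i(h\delta h^{-1})=h_i\,\rho_i(\delta)\,h_i^{-1}\quad\text{in }\PSL_2\CC
\end{equation*}
for all $\delta\in\Lambda$ and all $i$. On the left $\rho_i$ is the representation of $\Lambda_2$, and on the right that of $\Lambda_1$.
\end{definition}

A lattice has trivial centralizer in $\Isom(\HH)$, so $h$ determines each $h_i$. Inverses and composites of admissible isometries are admissible, and $h\mapsto h_i$ respects both operations.

\begin{theorem}\label{rigid}
Let $\Gamma^\circ$ be a normal subgroup of finite index in $\Gamma$, and let $\mathcal C\subset\Gamma$ be a coset of it. Suppose that a partner $\gamma^*\in\Gamma\sqcup\Gamma'$ has been assigned to every generic $\gamma\in\mathcal C$. Then there exist a generic $\gamma\in\mathcal C$ and an isometry $h$, admissible from $\Gamma$ to the group containing $\gamma^*$, such that $h\gamma h^{-1}=(\gamma^*)^{\pm1}$.
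\end{theorem}

The assignment $\gamma\mapsto\gamma^*$ is arbitrary. The proof occupies the rest of this section and the next.

\subsection{Notation}
Let $\Pi\subset\Gamma$ be a peripheral subgroup of a filled cusp. Choose independent elements $p,q\in\Pi\cap\Gamma^\circ$ whose images under $\rho_0$ have trace $2$. In a suitable basis of $\CC^2$,
\begin{equation*}
\rho_0(p)=\mat1101,\quad\rho_0(q)=\mat1\tau01,\quad\tau\notin\mathbb R.
\end{equation*}
Let $c(g)$ be the lower left entry of $\rho_0(g)$ in this basis. It vanishes only for $g\in\Pi$, and
\begin{equation}\label{linear}
\tr\rho_0(gq^jp^n)=\tr\rho_0(g)+c(g)(j\tau+n),\qquad c(g'p^mg)=m\,c(g')c(g)+c(g'g).
\end{equation}

Let $F$ be an algebraic closure of $K$. For large $i$ the element $\rho_i(p)$ is loxodromic, so $T_p$ is a non-constant function on $\cZ$. Hence an eigenvalue $x\in F$ of $\rho(p)$ is transcendental over $\QQ$. Fix a non-archimedean absolute value $|\cdot|_v$ on $F$ with $|x|_v>1$. Let $g\mapsto\hat g$ be a conjugate over $F$ of $\rho|_\Gamma$ such that
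\begin{equation*}
\hat p=\diag(x,x^{-1}).
\end{equation*}
We claim that
\begin{equation}\label{nonzero}
\text{for $g\in\Gamma\setminus\Pi$, all four entries of $\hat g$ are non-zero.}
\end{equation}
Otherwise $\hat p$ and $\hat g\hat p\hat g^{-1}$ have a common eigenvector, so their commutator has trace $2$. Evaluating at $y_0$, the parabolic elements $p$ and $gpg^{-1}$ have the same fixed point, and so $g\in\Pi$.

By a \textit{target} we mean one of the four subgroups
\begin{equation*}
\pm\rho(\Gamma),\quad\pm\tilde\rho(\Gamma),\quad\pm\rho(\Gamma'),\quad\pm\tilde\rho(\Gamma')
\end{equation*}
of $\SL_2A$. Evaluation at $y_0$, written $f\mapsto f^0$, maps a target $G$ isomorphically onto the preimage in $\SL_2\CC$ of a torsion-free lattice. So Lemma \ref{excursion} applies to $G$, with the norm $\|f^0\|$ and with $-I$ included in each peripheral subgroup. By Proposition \ref{partner} (1), for each generic $\gamma\in\mathcal C$ we can choose a target and an element $\gamma^\sharp$ of it such that
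\begin{equation*}
\gamma^\sharp\in\{\pm\rho(\gamma^*),\pm\tilde\rho(\gamma^*)\}\quad\text{and}\quad\tr\gamma^\sharp=\tr\hat\gamma.
\end{equation*}
Targets are finitely generated, so there is $C_0>1$ such that
\begin{equation}\label{word}
\text{every entry $a$ of an element $f$ of a target satisfies }|a|_v\leq C_0^{|f|}.
\end{equation}

In each target choose one peripheral subgroup $P$ for each cusp. It is a finitely generated abelian group. If it is not diagonalizable over $F$, it is conjugate to a group of matrices $\pm\mat1*01$, and hence it is bounded for $|\cdot|_v$. If it is diagonalizable, fix $U_P\in\SL_2F$ such that $U_P^{-1}PU_P$ is diagonal. Put $w:=\mat01{-1}0$. A \textit{frame} of the target is a pair $(P,U)$ with $U\in U_P\langle w\rangle$. Replacing $U$ by $Uw$ exchanges the diagonal entries of every matrix $U^{-1}fU$.

A frame is \textit{adapted} if $U\hat p^{\,e}U^{-1}\in P$ for some integer $e\geq1$. This is unaffected by replacing $U$ with $Uw$. There are finitely many frames, and we fix one $e$ that works for all the adapted ones.

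\subsection{The words $gp^n$}
\begin{lemma}\label{one}
Let $g\in\mathcal C\setminus\Pi$, and suppose that $gp^n$ is generic for all large $n$. Then there exist a generic $\gamma=gp^n$, an adapted frame $(P,U)$ of the target $G$ of $\gamma^\sharp$, and a conjugate $f$ of $\gamma^\sharp$ in $G$, such that $U^{-1}fU$ and $\hat\gamma$ have the same diagonal entries, in the same order.
\end{lemma}
\begin{proof}
Restrict to infinitely many $n$ for which the target $G$ is the same. Let $a,d$ be the diagonal entries of $\hat g$, which are non-zero by \eqref{nonzero}. Then
\begin{equation*}
\tr\,(gp^n)^\sharp=ax^n+dx^{-n}.
\end{equation*}
The value of this trace at $y_0$ is $O(n)$ by \eqref{linear}. By Lemma \ref{excursion} (1), $(gp^n)^\sharp$ has a conjugate $\delta_n\in G$ with $\|\delta_n^0\|=O(n)$. On the other hand $|\tr\delta_n|_v=|a|_v|x|_v^n$ for large $n$, so $|\delta_n|$ grows at least linearly by \eqref{word}.

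By Lemma \ref{excursion} (2), for infinitely many $n$ the element $\delta_n$ is conjugate in $G$ to $f'\pi_n$, where $f'$ is fixed and $\pi_n$ lies in a fixed peripheral subgroup $P$. The traces are unbounded for $|\cdot|_v$, so $P$ is diagonalizable. Take a frame $(P,U)$. Write $U^{-1}\pi_nU=\diag(z_n,z_n^{-1})$, and let $a',d'$ be the diagonal entries of $U^{-1}f'U$. Then
\begin{equation*}
ax^n+dx^{-n}=a'z_n+d'z_n^{-1}.
\end{equation*}
By Lemma \ref{four}, after replacing $U$ by $Uw$ if necessary, $ax^n=a'z_n$ and $dx^{-n}=d'z_n^{-1}$ for infinitely many $n$. For two such values $n<n'$ we get $U^{-1}\pi_{n'}\pi_n^{-1}U=\hat p^{\,n'-n}$, so the frame is adapted. Take $f=f'\pi_n$.
\end{proof}

\section{Rigidity of partners II (two cusp excursions)}\label{RII}
Lemma \ref{one} recovers the diagonal of a matrix. A second excursion recovers the whole matrix. We keep the notation of Section \ref{RI} and fix an element $g_1\in\Gamma^\circ\setminus\Pi$.

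\subsection{The words $g_1p^mgp^n$}
\begin{lemma}\label{two}
For every $g\in\mathcal C\setminus\Pi$ there is an element $g_2=p^mgq^jp^n$, with $m,n\in\ZZ$ and $0\leq j\leq3$, such that $\gamma:=g_1g_2$ is generic and the following holds. The target $G$ of $\gamma^\sharp$ has adapted frames $(P,U)$, $(P',U')$ and elements $f_1,f_2$ such that $f_1f_2$ is conjugate in $G$ to $\gamma^\sharp$, and the matrices $X:=U^{-1}f_1U'$ and $Y:=U'^{-1}f_2U$ satisfy
\begin{equation}\label{star}
X_{ab}\,Y_{ba}=(\hat g_1)_{ab}\,(\hat g_2)_{ba}\qquad(a,b\in\{1,2\}).
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1: genericity.} By \eqref{linear}, $c(g_1p^mg)\neq0$ for large $m$. For such $m$, consider $T(n):=\tr\rho_0(g_1p^mgq^jp^n)$ as a linear polynomial in $n$. The polynomial $(T^2-4)(\overline T^2-4)$ has coefficients in $k$. Its roots are $r_+-j\tau$, $r_--j\tau$ and their complex conjugates, where $r_+\neq r_-$ do not depend on $j$. A multiple root forces one of
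\begin{equation*}
r_+-j\tau,\quad r_--j\tau,\quad r_++r_--2j\tau
\end{equation*}
to be real, and each of these is real for at most one $j$. So the roots are distinct for some $j\in\{0,1,2,3\}$. By Theorem \ref{siegel}, $g_1p^mgq^jp^n$ is then generic for all large $n$. Fix a value of $j$ that works for infinitely many $m>0$. From now on $m$ ranges over an infinite set, which we shrink several times.

\textit{Step 2: the first excursion.} Apply Lemma \ref{one} to $g_1p^mgq^j\in\mathcal C\setminus\Pi$. It gives a generic element $\gamma_m=g_1p^mgq^jp^{n_m}$, a target $G$, an adapted frame $(P,U)$ and a conjugate $f^{(m)}$ of $\gamma_m^\sharp$. We may assume that $G$, $(P,U)$ and the residue $r$ of $n_m$ modulo $e$ do not depend on $m$. Put
\begin{equation*}
\pi:=U\hat p^{\,e}U^{-1}\in P,\qquad\varphi_m:=f^{(m)}\pi^{-(n_m-r)/e},\qquad g_3:=gq^jp^r.
\end{equation*}
Then
\begin{equation}\label{samediag}
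U^{-1}\varphi_mU\ \text{ and }\ \hat g_1\hat p^{\,m}\hat g_3\ \text{ have the same diagonal.}
\end{equation}
This remains true if $f^{(m)}$, and with it $\varphi_m$, is conjugated by an element of $P$.

\textit{Step 3: the size of $\varphi_m$.} By \eqref{samediag},
\begin{equation*}
\tr\varphi_m=T_{g_1p^mg_3}\quad\text{and}\quad\tr(\varphi_m\pi)=T_{g_1p^mg_3p^e}.
\end{equation*}
The matrix $\pi^0$ has trace $2$ and is not the identity. Take a basis of $\CC^2$ in which $\pi^0=\mat1101$, and write $\varphi_m^0=\mat{a_m}{b_m}{c_m}{d_m}$ in this basis. Evaluating the two identities at $y_0$ and using \eqref{linear}, we find
\begin{equation*}
a_m+d_m=O(m),\qquad c_m=e\,c(g_1p^mg_3)=e\,c(g_1)c(g_3)\,m+O(1).
\end{equation*}
Here $c(g_1)c(g_3)\neq0$. Conjugation by $P$ fixes $c_m$ and shifts $a_m/c_m$ by the elements of a lattice in $\CC$. So we may assume that $a_m/c_m$ is bounded. Then $a_m$, $d_m$ and $b_m=(a_md_m-1)/c_m$ are all $O(m)$, that is, $\|\varphi_m^0\|=O(m)$.

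By \eqref{samediag} and \eqref{nonzero}, the upper left entry of $U^{-1}\varphi_mU$ grows exponentially for $|\cdot|_v$. Hence $|\varphi_m|$ grows at least linearly, by \eqref{word}.

\textit{Step 4: the second excursion.} By Lemma \ref{excursion} (2), we may assume $\varphi_m=f_1\pi'_mf$, where $f_1,f\in G$ are fixed and $\pi'_m$ lies in a fixed peripheral subgroup $P'$. This subgroup is unbounded for $|\cdot|_v$, so it has a frame $(P',U')$. Write
\begin{equation*}
X:=U^{-1}f_1U',\qquad Y':=U'^{-1}fU,\qquad U'^{-1}\pi'_mU'=\diag(z_m,z_m^{-1}).
\end{equation*}
Then \eqref{samediag} says that, for $a=1,2$,
\begin{equation}\label{terms}
(\hat g_1)_{a1}(\hat g_3)_{1a}\,x^m+(\hat g_1)_{a2}(\hat g_3)_{2a}\,x^{-m}=X_{a1}Y'_{1a}\,z_m+X_{a2}Y'_{2a}\,z_m^{-1}.
\end{equation}
Replacing $U'$ by $U'w$ exchanges the two terms on the right. So, by Lemma \ref{four}, we may assume that \eqref{terms} holds term by term for $a=1$. Then $z_m/x^m$ is constant, which shows that $(P',U')$ is adapted. For $a=2$, equation \eqref{terms} is now a fixed linear relation between $x^m$ and $x^{-m}$, valid for infinitely many $m$. Thus it also holds term by term.

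Finally, fix one $m$, and put $n:=n_m$ and $f_2:=\pi'_mf\pi^{(n-r)/e}$. Then $f_1f_2=f^{(m)}$ and
\begin{equation*}
Y=\diag(z_m,z_m^{-1})\,Y'\hat p^{\,n-r},\qquad\hat g_2=\hat p^{\,m}\hat g_3\,\hat p^{\,n-r}.
\end{equation*}
So the termwise equalities in \eqref{terms} give \eqref{star}.
\end{proof}

\subsection{Finitely many conjugating matrices}
For a target $G$ and $H\in\SL_2F$, define the subgroup
\begin{equation*}
\Lambda(G,H):=\{\delta\in\Gamma\,:\,H\hat\delta H^{-1}\in G\}.
\end{equation*}

\begin{lemma}\label{finite}
There is a finite set $\mathcal H$ of pairs $(G,H)$ with the following property. For every $g\in\mathcal C\setminus\Pi$ there exist $(G,H)\in\mathcal H$ and a generic element $\gamma=g_1p^mgq^jp^n$, with $0\leq j\leq3$, such that
\begin{enumerate}
\item $G$ is the target of $\gamma^\sharp$, and $H\hat\gamma H^{-1}$ is conjugate in $G$ to $(\gamma^\sharp)^{\pm1}$;
\item $\Lambda(G,H)$ contains $p^e$ and $g_1p^eg_1^{-1}$.
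\end{enumerate}
\end{lemma}
\begin{proof}
Take the data given by Lemma \ref{two}. For $S\in\SL_2F$ put $\Delta(S):=S_{11}S_{22}$, so that $S_{12}S_{21}=\Delta(S)-1$. By \eqref{star},
\begin{equation*}
\Delta(X)\Delta(Y)=\Delta(\hat g_1)\Delta(\hat g_2),\qquad(\Delta(X)-1)(\Delta(Y)-1)=(\Delta(\hat g_1)-1)(\Delta(\hat g_2)-1).
\end{equation*}
Hence $\Delta(\hat g_1)$ equals $\Delta(X)$ or $\Delta(Y)$. Since $w^{-1}S^{-1}w$ is the transpose $S^T$, the substitution
\begin{equation*}
(f_1,f_2,U,U')\longmapsto(f_2^{-1},f_1^{-1},Uw,U'w)
\end{equation*}
replaces $(X,Y)$ by $(Y^T,X^T)$. It preserves \eqref{star} and inverts $f_1f_2$. So we may assume that $\Delta(X)=\Delta(\hat g_1)$ and that $f_1f_2$ is conjugate in $G$ to $(\gamma^\sharp)^{\pm1}$.

We next show that $f_1$ lies in one of finitely many double cosets $PfP'$, independently of $g$. Put $\pi:=U\hat p^{\,e}U^{-1}\in P$ and $\pi':=U'\hat p^{\,e}U'^{-1}\in P'$. The trace of $\hat p^{\,e}S\hat p^{\,e}S^{-1}$ is $2+\Delta(S)(x^e-x^{-e})^2$. Taking $S=X$ and $S=\hat g_1$ gives
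\begin{equation*}
\tr(\pi f_1\pi'f_1^{-1})=T_{p^eg_1p^eg_1^{-1}}.
\end{equation*}
The value of the right side at $y_0$ is $2-e^2c(g_1)^2\neq2$. Fix horoballs $B$ and $B'$ centered at the fixed points of $\pi^0$ and $\pi'^0$. At $y_0$, the number $|\tr(\pi f_1\pi'f_1^{-1})-2|$ is a constant times the exponential of the signed distance from $B$ to $f_1^0B'$, where the constant does not depend on $f_1$. So this distance is prescribed. The orbit of $B'$ is locally finite and $P$ acts cocompactly on $\partial B$. This leaves finitely many double cosets.

For $\alpha\in P$ and $\beta\in P'$, replacing $(f_1,f_2)$ by $(\alpha f_1\beta,\beta^{-1}f_2\alpha^{-1})$ preserves \eqref{star}, $\Delta(X)$ and the conjugacy class of $f_1f_2$. Thus we may assume that $(G,U,U',f_1)$ belongs to a finite set independent of $g$.

Since $\Delta(X)=\Delta(\hat g_1)\notin\{0,1\}$, there are diagonal matrices $D_1,D_2\in\SL_2F$ with $\hat g_1=D_1XD_2$. Fix one choice for each member of the finite set. Then \eqref{star} and \eqref{nonzero} give $Y=D_2\hat g_2D_1$. With $H:=UD_1^{-1}$ we obtain
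\begin{equation*}
H\hat g_1\hat g_2H^{-1}=UXYU^{-1}=f_1f_2,\qquad H\hat p^{\,e}H^{-1}=\pi,\qquad H\hat g_1\hat p^{\,e}\hat g_1^{-1}H^{-1}=f_1\pi'f_1^{-1}.
\end{equation*}
This proves (1) and (2).
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Remove from $\mathcal H$ the pairs that do not occur in Lemma \ref{finite} for any $g$. By part (1) of the lemma, each $g\in\mathcal C\setminus\Pi$ satisfies $g_1p^mgq^jp^n\in\Lambda(G,H)$ for some $(G,H)\in\mathcal H$. By part (2), this relation depends only on $m$ and $n$ modulo $e$. Therefore
\begin{equation*}
\mathcal C\subset\Pi\ \cup\bigcup_{(G,H)\in\mathcal H}\ \bigcup_{\substack{0\leq m,n<e\\0\leq j\leq3}}p^{-m}g_1^{-1}\,\Lambda(G,H)\,p^{-n}q^{-j}.
\end{equation*}
Each set in the double union is a coset of a conjugate of some $\Lambda(G,H)$. Finitely many translates of $\mathcal C$ cover $\Gamma$, and $\Pi$ has infinite index. By Theorem \ref{neumann}, some $\Lambda:=\Lambda(G,H)$ has finite index in $\Gamma$.

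This pair $(G,H)$ occurs in Lemma \ref{finite} together with some generic $\gamma\in\mathcal C$. Multiplying $H$ on the left by an element of $G$ does not change $\Lambda$, so we may assume $H\hat\gamma H^{-1}=(\gamma^\sharp)^{\pm1}$. Write $G=\pm\sigma(\Lambda_2)$, where $\sigma\in\{\rho,\tilde\rho\}$ and $\Lambda_2\in\{\Gamma,\Gamma'\}$ is the group containing $\gamma^*$. Since $G\cong\{\pm1\}\times\Lambda_2$, there are homomorphisms $\nu:\Lambda\to\{\pm1\}$ and $\phi:\Lambda\to\Lambda_2$ with
\begin{equation*}
H\hat\delta H^{-1}=\nu(\delta)\,\sigma(\phi(\delta))\quad(\delta\in\Lambda),\qquad\phi(\gamma)=(\gamma^*)^{\pm1}.
\end{equation*}
Take traces and evaluate at $y_i$, for any $i\geq0$. Then $\rho_i|_\Lambda$ has the same character as $\nu\cdot(\rho_i\circ\phi)$ or as its complex conjugate. The image of $\rho_i|_\Lambda$ is a lattice, so this representation is irreducible and is determined up to conjugacy by its character. Hence there is an isometry $h_i$, orientation reversing if $\sigma=\tilde\rho$, with $\rho_i(\phi(\delta))=h_i\rho_i(\delta)h_i^{-1}$ in $\PSL_2\CC$ for all $\delta\in\Lambda$. For $i=0$ this says that $\phi$ is conjugation by $h:=h_0$. So $h$ is admissible and $h\gamma h^{-1}=(\gamma^*)^{\pm1}$.\qed

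\section{Proofs of Theorems \ref{mainA}-\ref{mainB}}\label{Proofs}
\subsection{Lengths $\Longrightarrow$ Commensurability}
\begin{proof}[Proof of Theorem \ref{mainA}]
Suppose the theorem fails for some $V$. Then there are pairs $(\cN_i,\cN'_i)$ of volume at most $V$ with $\sys\cN_i<1/i$ and $\cL(\cN_i)\cap(0,i]\subset\cL(\cN'_i)$, such that no cover of $\cN_i$ of degree at most $i$ covers $\cN'_i$. Pass to a subsequence as in Section \ref{ZP}.

By Proposition \ref{partner} (2), every generic $\gamma\in\Gamma$ has a partner in $\Gamma'$. Theorem \ref{rigid}, with $\mathcal C=\Gamma^\circ=\Gamma$, gives an isometry $h$ that is admissible from $\Gamma$ to $\Gamma'$. Let $\Lambda\subset\Gamma$ be a corresponding subgroup of finite index. Then $\HH/\rho_i(\Lambda)$ covers $\cN_i$ with degree at most $[\Gamma:\Lambda]$, and $h_i$ induces a covering from it to $\cN'_i$. This is a contradiction for large $i$.
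\end{proof}

\subsection{Multiplicities $\Longrightarrow$ Sunada pair}
In the setting of Section \ref{ZP}, let $\Omega$ be the group of isometries that are admissible from $\Gamma$ to itself. It contains $\Gamma$, and $h\mapsto h_i$ extends $\Gamma\to\Gamma_i$ to a homomorphism $\Omega\to\Isom(\HH)$. The following lemma holds even if $\Gamma$ is arithmetic.

\begin{lemma}\label{lattice}
$\Omega$ is a lattice, and so $[\Omega:\Gamma]<\infty$.
\end{lemma}
\begin{proof}
Let $\Pi$ be a peripheral subgroup of a filled cusp, with fixed point $\xi$, and let $B$ be a horoball centered at $\xi$. We claim that every $h\in\Omega$ fixing $\xi$ preserves $B$.

Take $1\neq p\in\Pi$ in a finite index subgroup corresponding to $h$, and put $p':=hph^{-1}\in\Pi$. Let $S_i$ and $S'_i$ be the traceless parts of $\rho_i(p)$ and $\rho_i(p')$. They commute and $S_i\to S_0\neq0$. So $S'_i=\kappa_iS_i$ for $i=0$ and for large $i$, with $\kappa_i\to\kappa_0$. Taking determinants gives
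\begin{equation*}
\tr^2\rho_i(p')-4=\kappa_i^2\,\big(\tr^2\rho_i(p)-4\big).
\end{equation*}
For large $i$, the elements $\rho_i(p)$ and $\rho_i(p')$ are loxodromic and conjugate in $\Isom(\HH)$, so $|\kappa_i|=1$. Hence $|\kappa_0|=1$. This means that $p$ and $p'$ translate $\partial B$ by the same Euclidean distance, so $hB=B$.

Thus the family $\Omega B$ has exactly one horoball at each point of $\Omega\xi$. As $\Omega$ commensurates $\Gamma$, these points are parabolic fixed points of $\Gamma$. So $\Omega B$ is a finite union of $\Gamma$-orbits and is locally finite. An element of $\Omega$ close enough to the identity preserves orientation and fixes three chosen members of this family, so it is trivial. Therefore $\Omega$ is discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
By Theorem \ref{sunada}, (2) implies (1) and (3). Suppose that one of the converse implications fails for every $\epsilon$ and $L$. By Section \ref{spectra}, there exist $s\in\{0,1\}$ and pairs $(\cN_i,\cN'_i)$ of volume at most $V$, none of them a Sunada pair, such that
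\begin{equation}\label{equalW}
\sys\cN_i\to0\quad\text{and}\quad W^s_{\cN_i}=W^s_{\cN'_i}\ \text{ on }(0,i].
\end{equation}
The sets $\cL(\cN_i)$ and $\cL(\cN'_i)$ then agree on $(0,i]$, and so $\sys\cN'_i\to0$ as well. Pass to a subsequence as in Section \ref{ZP}.

As in the proof of Theorem \ref{mainA}, some isometry $h$ is admissible from $\Gamma$ to $\Gamma'$. We identify $\Gamma'$ with the subgroup $h^{-1}\Gamma'h$ of $\Omega$, and $\Gamma'_i$ with $h_i^{-1}\Gamma'_ih_i$. Then $\Omega\to\Isom(\HH)$ maps $\Gamma'$ onto $\Gamma'_i$, and every admissible isometry between any two of $\Gamma,\Gamma'$ becomes an element of $\Omega$. By Lemma \ref{lattice}, $\Gamma\cap\Gamma'$ contains a normal subgroup $\Gamma^\circ$ of $\Omega$ of finite index. The characters $\chi_\Gamma$ and $\chi_{\Gamma'}$ of $\CC[\Omega/\Gamma]$ and $\CC[\Omega/\Gamma']$ are constant on its cosets. We show that they are equal.

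Let $\mathcal C\subset\Gamma$ be a coset of $\Gamma^\circ$. There is a generic $\gamma\in\mathcal C$ all of whose partners are conjugate in $\Omega$ to $\gamma^{\pm1}$. Indeed, otherwise we could assign to each generic $\gamma\in\mathcal C$ a partner that is not, contrary to Theorem \ref{rigid}. Conversely, every $\Omega$-conjugate of $\gamma^{\pm1}$ in $\Gamma$ or $\Gamma'$ is a partner of $\gamma$.

Consider the conjugacy classes of $\Gamma_i$ of length $\ell_i(\gamma)$. Each core accounts for at most two of them. The contribution of these to $W^s_{\cN_i}(\ell_i(\gamma))$ tends to $0$, because the core lengths tend to $0$ and $|\tr^2\delta-4|\geq4\sinh^2(\ell(\delta)/2)$. By Theorem \ref{JT} (3) and (2), the other classes are represented by elements of a fixed finite subset of $\Gamma$. For large $i$, only partners of $\gamma$ can occur among these elements. On the other hand, by Proposition \ref{partner} (1), every partner has length $\ell_i(\gamma)$ for all $i\geq0$. In particular the partners in $\Gamma$ form finitely many conjugacy classes $[\delta]$. Lemmas \ref{classes} and \ref{count} now give
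\begin{equation*}
\lim_{i\to\infty}W^s_{\cN_i}(\ell_i(\gamma))=\frac{1}{|\tr^2\gamma-4|^s}\sum_{[\delta]}\ell^{\mathrm{pr}}(\delta)=\frac{m_\gamma c_\gamma}{|\tr^2\gamma-4|^s}\,\chi_\Gamma(\gamma).
\end{equation*}
Here $m_\gamma=1$ if $\gamma$ is conjugate to $\gamma^{-1}$ in $\Omega$, and $m_\gamma=2$ otherwise. The same argument applies to $\cN'_i$, with $\chi_{\Gamma'}$ in place of $\chi_\Gamma$. By \eqref{equalW}, $\chi_\Gamma(\gamma)=\chi_{\Gamma'}(\gamma)$.

Since $\mathcal C$ was arbitrary, the two characters agree on $\Gamma$. Theorem \ref{rigid} also holds with $\Gamma$ and $\Gamma'$ exchanged, because $\HH/\Gamma'$ has a filled cusp too. So they agree on $\Gamma'$. Both vanish on elements of $\Omega$ that are conjugate into neither subgroup. Hence $\CC[\Omega/\Gamma]\cong\CC[\Omega/\Gamma']$.

Finally, let $\Omega_i$ be the image of $\Omega$ under $h\mapsto h_i$. It contains $\Gamma_i$ with finite index, so it is a lattice. Taking invariants under the kernel of $\Omega\to\Omega_i$ gives $\CC[\Omega_i/\Gamma_i]\cong\CC[\Omega_i/\Gamma'_i]$. Thus $(\cN_i,\cN'_i)$ is a Sunada pair, a contradiction.
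\end{proof}

\subsection{Proofs of Corollaries \ref{cor1}-\ref{cor2}}
\begin{proof}[Proof of Corollary \ref{cor1}]
Isospectral manifolds have the same volume, and only finitely many manifolds of volume at most $V$ satisfy $\sys\cN\geq\epsilon$. Apply Theorems \ref{mainB} and \ref{sunada}. The last statement follows because Dehn filling decreases volume \cite{thurston}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Take $\epsilon$ small enough for Theorems \ref{mainA} and \ref{mainB}. By \cite{borel}, we may also assume that no arithmetic manifold of volume at most $V$ has $\sys\cN<\epsilon$. The finitely many manifolds with $\sys\cN\geq\epsilon$ are handled by enlarging $c$ and $L$. Statement (2) then follows from Theorems \ref{mainB} and \ref{sunada}.

For (1), suppose $\sys\cN<\epsilon$. By Margulis' theorem \cite[Chapter 10]{mr}, the commensurator $\Omega$ of $\pi_1(\cN)$ in $\Isom(\HH)$ is a lattice. Its covolume is at least a universal constant $v_0>0$ \cite{km}. So $[\Omega:\pi_1(\cN)]\leq V/v_0$, and the rank of $\Omega$ is bounded in terms of $V$. By Theorem \ref{mainA}, every $\cN'$ of volume at most $V$ with $\cL(\cN')=\cL(\cN)$ is the quotient of $\HH$ by a subgroup of $\Omega$ of index at most $V/v_0$. The number of such subgroups is bounded in terms of $V$.
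\end{proof}

\end{document}
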